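# Positively oriented solutions of the gluing equations can have any homotopy type

Claude

*Autonomous unpublished manuscript*

**Abstract.** The positively oriented solutions of Thurston's edge equations for an ideal triangulation form a complex manifold. We show that its topology is unrestricted, even when the triangulation is geometric. There can be arbitrarily many components, and the component of the complete structure can have the homotopy type of any finite connected complex. The proof uses nearly flat tetrahedra to impose inequalities between the holonomies of different cusps and assembles these inequalities into programs that evaluate polynomials.

## 1. Introduction

An ideal hyperbolic tetrahedron is described by one complex number $z$ and is positively oriented if $\operatorname{Im}z>0$. Given an ideal triangulation $\mathcal T$ of an oriented 3-manifold $M$ with $k$ torus cusps, Thurston's edge equations [Th] say when such tetrahedra close up around the edges. Let $V^+(\mathcal T)$ be the set of positively oriented solutions. Each of its points is a hyperbolic structure on $M$, usually incomplete. We call $\mathcal T$ *geometric* if the complete structure is among them. In this case, $V_0^+(\mathcal T)$ denotes the component containing it, that is, the structures we can reach from the complete one without flattening a tetrahedron.

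Locally, $V^+(\mathcal T)$ is well understood. Neumann and Zagier [NZ] determined the redundancy among the edge equations, and Choi [Ch] proved that $V^+(\mathcal T)$ is a complex manifold of dimension $k$. Futer, Purcell and Schleimer [FPS] recently used Choi's theorem to show that certain Dehn fillings are not realized by a positively oriented solution on any triangulation.

Much less is known globally. For the figure-eight knot, Thurston found $V^+(\mathcal T)$ to be a half-plane with a slit. The method of Casson and Rivin [Ri, FG] might lead one to expect a cell in general, since it describes positively oriented solutions as maxima of a strictly concave function on parallel slices of a convex polytope. This raises the question of whether $V^+(\mathcal T)$ is connected for a geometric triangulation, and whether $V_0^+(\mathcal T)$ is contractible. We are not aware of an earlier answer. The aim of this paper is to show that both can fail and to determine which homotopy types occur.

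Results of this kind go back to Mnëv [Mn], and our strategy of building a computer out of geometric parts follows his work and that of Kapovich and Millson on linkages [KM1]. There is also a universality theorem for representation varieties of 3-manifold groups [KM2]. It concerns singularities, which Choi's theorem excludes here.

We start with manifolds glued from octahedral blocks as in [CT, CFMP]. The shape of each block depends only on the cusps passing through it (Section 3). Four vertices of a regular ideal octahedron lie on a circle, so we can insert a flat tetrahedron there, as in [PP]. A long Dehn filling makes this tetrahedron slightly positive, and asking it to stay positive is an inequality between cusp holonomies. We call this device a *valve* (Section 4). Two opposite valves enforce an equation up to an arbitrarily small error, and these equations suffice to add and multiply (Section 5). In Section 6, we deduce:

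**Theorem 1.1.** *For every non-empty finite simplicial complex $K$, there is an orientable cusped hyperbolic 3-manifold with a geometric ideal triangulation $\mathcal T$ such that a union of components of $V^+(\mathcal T)$, including $V_0^+(\mathcal T)$, is homotopy equivalent to $K$.*

**Corollary 1.2.** *As $\mathcal T$ ranges over geometric triangulations:*

1. *The homotopy types of $V_0^+(\mathcal T)$ are exactly those of finite connected complexes.*
2. *The number of components of $V^+(\mathcal T)$ is unbounded.*
3. *No algorithm decides whether $V_0^+(\mathcal T)$ is simply connected.*

Section 7 explains what the construction leaves open.

## 2. Gluing equations and labellings

Consider an oriented ideal polyhedron with triangular faces whose vertices are labelled by distinct points of $\mathbb CP^1$. The labels up to Möbius transformations are its *shape*. We often write a vertex for its label. An edge $jk$ with adjacent faces $jkl$ and $jkl'$ has a cross ratio $z_{jk}$ as its *edge parameter*. If $j=\infty$, it equals $(l'-k)/(l-k)$, where the orientation determines the order of $l$ and $l'$. Reversing the orientation inverts all edge parameters.

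For a decomposition of $M$ into such polyhedra, the *edge equations* say that the parameters around each edge multiply to $1$. For positively oriented tetrahedra, the angles around each edge then add up to exactly $2\pi$. Indeed, each sum is a positive multiple of $2\pi$, and there are as many edges as tetrahedra.

**Definition 2.1.** A *labelling* of $M$ is a representation $\rho:\pi_1M\to\mathrm{PSL}_2(\mathbb C)$, called the holonomy, together with a $\rho$-equivariant map from the ideal vertices of the universal cover to $\mathbb CP^1$.

Developing a solution of the edge equations gives a labelling. Conversely, a labelling gives a solution on every decomposition whose polyhedra receive distinct labels. A positively oriented solution is the complete structure if the peripheral holonomy consists of parabolics [Th].

The following is part of [Ch, Corollary 4.14]; see also [FPS, Section 2].

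**Theorem 2.2 (Choi).** *For an ideal triangulation $\mathcal T$ of an oriented hyperbolic 3-manifold with $k$ cusps, $V^+(\mathcal T)$ is a complex manifold of dimension $k$.*

It allows us to find entire components without solving the edge equations globally.

**Lemma 2.3.** *Let $\mathcal T$ be as in Theorem 2.2. Let $Z$ be a continuous injection from a compact set $X\subset\mathbb C^k$ to the solutions of the edge equations. If $U=Z^{-1}(V^+(\mathcal T))$ lies in the interior of $X$, then $Z$ maps $U$ homeomorphically onto a union of components of $V^+(\mathcal T)$.*

*Proof.* The set $U$ is open in $\mathbb C^k$, so $Z|_U$ is an open embedding by invariance of domain. Its image is $Z(X)\cap V^+(\mathcal T)$, which is closed in $V^+(\mathcal T)$. ∎

## 3. Blocks and networks

Let $O$ be an ideal octahedron with poles $p,o$ and equator $a,b,c,d$. Color the faces $pab,pcd,obc,oda$ white and the others black.

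**Definition 3.1.** A *block* consists of $O$ and its mirror image $O'$, glued along corresponding white faces. A shape of the block is a pair of shapes for $O$ and $O'$. In the *regular* shape, $O$ has labels
$$(p,o,a,b,c,d)=(\infty,0,1,i,-1,-i)$$
and $O'$ has the complex conjugate labels.

All edge parameters of the regular shape equal $i$. We only consider shapes close to it. They form a complex manifold of dimension $6$.

The boundary of a block consists of four thrice-punctured spheres $pbc$, $pda$, $oab$, $ocd$, which we call *pants*. Every edge lies in one of them and every vertex in two. Let $z_{jk}$ and $z'_{jk}$ be the edge parameters in $O$ and $O'$. For a pants $P=jkl$, put
$$\sigma_{jk}=\log(-z_{jk}z'_{jk}),\qquad h_j(P)=\sigma_{jk}+\sigma_{jl}.$$
The parameters around a vertex of an octahedron multiply to $1$. Thus $h_j(P)=-h_j(P')$ for the two pants containing $j$. We fix signs by
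$$u_a=h_a(oab),\quad u_b=h_b(oab),\quad u_c=h_c(ocd),\quad u_d=h_d(ocd),\quad u_o=h_o(oab),\quad u_p=h_p(pda).$$

These numbers are logarithms of holonomies. For a white face $W$, let $g_W$ be the Möbius transformation taking its labels in $O'$ to its labels in $O$. If $p=\infty$ in both octahedra, then
$$\exp u_p=\frac{(d-c)/(b-a)}{(d'-c')/(b'-a')},$$
which is the multiplier of the affine map $g_{pcd}\,g_{pab}^{-1}$. Likewise, if $W,W'$ are the white faces at any vertex $j$, then $g_Wg_{W'}^{-1}$ fixes $j$ with multiplier $\exp(\pm u_j)$. This is the holonomy of the *meridian* at $j$. It is a non-trivial parabolic for the regular shape.

We measure the flatness of the equator of $O$ by
$$\Phi=\log(-\chi),\qquad \chi=\frac{(a-b)(c-d)}{(a-d)(c-b)}.$$

**Lemma 3.2.** *The six numbers $u_j$ are holomorphic coordinates near the regular shape. The function $\Phi$ vanishes there and has linear part*
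$$-\tfrac i4\big((1+i)(u_a+u_c)+(1-i)(u_b+u_d)\big).$$

*Proof.* Label $O$ by $(\infty,0,1,w,-1,-w)$ with $w=i\exp s$. Then
$$z_{ab}=w,\qquad z_{oa}=\frac{w-1}{w+1},\qquad z_{ob}=\frac{1+w}{1-w},\qquad \chi=z_{ob}^{-2}.$$
Label $O'$ in the same way using $w'=-i\exp s'$. Its parameters are the reciprocals of these expressions. To first order,
$$u_a=u_c=(s-s')-i(s+s'),\qquad u_b=u_d=(s-s')+i(s+s'),\qquad \Phi=-2is, \tag{1}$$
and $u_p=u_o=0$.

The half-turn about the axis $po$ preserves the coloring. It exchanges $u_a$ with $u_c$ and $u_b$ with $u_d$, and negates $u_p$ and $u_o$. By (1), its fixed plane in $\mathbb C^6$ lies in the image of the derivative of $u=(u_j)$. A color-preserving rotation of order three gives the same statement for the other two half-turns. Each half-turn has trace $-2$, so the Klein four-group has no invariant vector and the three fixed planes span $\mathbb C^6$. Hence the derivative is an isomorphism.

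Solving (1) gives $4s=(1+i)u_a+(1-i)u_b$. This determines the linear part of $\Phi$ on the first fixed plane, and therefore everywhere, since $\Phi$ is invariant under the first half-turn. ∎

**Lemma 3.3.** *The function $\Phi$ is even in $u_p$ and even in $u_o$. In its Taylor series, $u_p^2$ has coefficient $-1/16$ and $u_o^2$ has coefficient $1/16$.*

*Proof.* Normalize so that $g_{pab}$ is the identity. For small $u_p\ne0$, the transformation $g_{pcd}$ has a second fixed point close to $p$. Use this point as the new label of $p$ in both octahedra. No $g_W$ changes, so $u_p$ is negated while the other coordinates and $\chi$ stay the same. Thus $\Phi$ is even in $u_p$.

For small $\theta>0$, inscribe two mutually tangent circles in a wedge of angle $\theta$. Let $o$ be the point where they touch and let $p=\infty$. Take their points of contact with the wedge as the remaining labels:
$$a=1,\quad b=A,\quad c=Ae^{i\theta},\quad d=e^{i\theta},\qquad\text{where } A=\frac{1+\sin(\theta/2)}{1-\sin(\theta/2)}.$$
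Give $O'$ the conjugate labels. This shape tends to the regular one as $\theta\to0$. The white faces span the two circles and the two sides of the wedge, and $g_Wg_{W'}^{-1}$ is the product of the corresponding reflections. Hence $u_p=\pm2i\theta$ and all other coordinates vanish. We compute $\chi=-1/\cos^2(\theta/2)$, so
$$\Phi=\theta^2/4+O(\theta^4)=-u_p^2/16+O(u_p^4).$$
The half-turn about the axis $ac$ exchanges the poles and inverts $\chi$. This gives the statements about $u_o$. ∎

Every bijection between the punctures of two pants is realized by a unique orientation-reversing simplicial map.

**Definition 3.4.** A *network* is a connected manifold obtained from finitely many blocks by gluing all pants in pairs using such maps.

The link of a vertex of a block is an annulus running from one pants to another, which we call a *strand*. The cusps of a network are the cycles of strands. We choose a direction for each cycle.

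**Lemma 3.5.** *Assign a small number $u_j$ to each cusp of a network. Give each block the shape for which $h_j(P)=u_j$ whenever the cusp $j$ leaves the block through $P$. These shapes solve the edge equations.*

*Proof.* If $P$ is glued to $Q$, then $h_j(P)=-h_j(Q)$ at all three punctures. Since $2\sigma_{jk}=h_j+h_k-h_l$, the two values of $\sigma$ at each edge cancel. The product of the four parameters around the edge is the exponential of their sum. ∎

Note that the meaning of "small" does not depend on the network, since each block is treated separately.

## 4. Valves

### 4.1. Inserting a valve

**Definition 4.1.** Take two blocks $B_1,B_2$. Glue their pants $pbc$ to each other and their pants $pda$ to each other, matching equal letters. Then glue $ocd$ of $B_1$ to $oab$ of $B_2$ by $(o,c,d)\mapsto(o,a,b)$ or by $(o,c,d)\mapsto(o,b,a)$. The result is a *valve* of type I or II, respectively.

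The two strands at $p$ form a cusp, the *private cusp* of the valve. The other strands join into three paths between the free pants, $oab$ of $B_1$ and $ocd$ of $B_2$.

Choose a pants in a network, one of its sides, and an ordering of its punctures. We can cut along it and insert a valve without changing how the cusps are connected. We do so with $oab$ of $B_1$ facing the chosen side and $a,b,o$ matching the punctures in order. Several valves can be inserted in a row.

Let $v=(v_1,v_2,v_3)$ list the numbers assigned to the cusps through these punctures, with a minus sign for a cusp directed away from the chosen side. Let $t$ be the number assigned to the private cusp. Following the strands shows that $B_1$ has $u_p=\pm t$, $u_o=v_3$, and
$$(u_a,u_b,u_c,u_d)=(v_1,v_2,v_1,v_2)\quad\text{or}\quad(v_1,v_2,v_2,v_1),$$
according to the type. By Lemma 3.3, the function $\Phi$ of $B_1$ satisfies
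$$-2\operatorname{Im}\Phi=F(v)-2\operatorname{Im}\big(t^2\Psi(t,v)\big), \tag{2}$$
where $\Psi$ is holomorphic, $\Psi(0)=-1/16$, and $F$ is real analytic. We use the real coordinates
$$x(u)=\operatorname{Re}\big((1+i)u\big),\qquad y(u)=\operatorname{Re}\big((1-i)u\big),$$
in which $\operatorname{Im}u^2=(y^2-x^2)/2$. Lemmas 3.2 and 3.3 give, for the two types,
$$
\begin{aligned}
F_{\rm I}(v)&=x(v_1)+y(v_2)-\tfrac1{16}\big(y(v_3)^2-x(v_3)^2\big)+O\big(|v_1|^2+|v_2|^2+|v|^3\big),\\
F_{\rm II}(v)&=\tfrac12\big(x(v_1)+y(v_1)+x(v_2)+y(v_2)\big)+O\big(|v|^2\big).
\end{aligned} \tag{3}
$$

### 4.2. Triangulating and filling

Split every octahedron outside the valves into four tetrahedra around an axis. Inside a valve, we proceed in three steps. The last two follow the use of two-tetrahedron cusps and layered solid tori in [GS, FHH, HP].

**Step I: The thin tetrahedron.** Cut each of the four octahedra along its equator into two pyramids. Choose one of the diagonals $ac$, $bd$ and use it to split all pyramids into two tetrahedra, with one exception. For the pyramid with apex $o$ in the octahedron $O$ of $B_1$, use the other diagonal. Insert a tetrahedron $abcd$ between the two mismatched pyramids and call it *thin*.

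The two choices of diagonal give the thin tetrahedron opposite orientations. Since $\chi=-\exp\Phi$, it is positively oriented exactly when
$$-\varepsilon\operatorname{Im}\Phi>0, \tag{4}$$
where we are free to choose the *sign* $\varepsilon=\pm1$.

**Step II: Simplifying the private cusp.** Suppose we chose $ac$; the other case is symmetric. For the regular shape, the private cusp is the torus $\mathbb C/\Lambda$ with $\Lambda=2\mathbb Z[i]$ and with $a,b,c,d$ at $0,1,1+i,i$. Its meridian is $\mu=2i$.

The four tetrahedra around the edge $pb$ form a regular octahedron. Retriangulate it around the axis joining two copies of $a$, and do the same at $pd$. Now the four tetrahedra around $pc$ form a regular octahedron, whose equator is a square of side $2$. Retriangulate it around either diagonal $\gamma=\mu\pm2$ of this square.

All new tetrahedra are quarters of regular octahedra, so they stay positively oriented for small $(t,v)$. Only two of them have $p$ as a vertex. They form the cone over a once-punctured torus with edges $\gamma$, $\mu$ and $\gamma-\mu$.

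**Step III: Filling.** Choose an integer $N\ge2$, the *length* of the valve. We fill the private cusp along $\mu+N\gamma$. Identify $\Lambda/\langle\mu+N\gamma\rangle$ with $\mathbb Z$ by sending $\gamma$ to $1$. The triangles of the punctured torus then have vertices $(0,1,N+1)$ and $(0,N,N+1)$, up to translation.

Replace the cone by the tetrahedra
$$T_l=(0,1,l,l+1),\qquad 2\le l\le N,$$
gluing faces that agree up to translation. This is the standard layered solid torus whose meridian meets the boundary edges $1$, $N$ and $N+1$ times, so the replacement performs the desired filling.

### 4.3. Shapes after filling

**Theorem 4.2.** *There are universal constants $r>0$ and $N_*$ with the following property. Take a network with $k$ cusps and insert valves with any types and signs and with lengths at least $N_*$. Let $\mathcal T$ be the resulting triangulation after filling the private cusps. Then there is a holomorphic injection $Z$ from $\{u\in\mathbb C^k:|u_j|<r\}$ to the solutions of the edge equations of $\mathcal T$ such that:*

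1. *All tetrahedra other than the thin ones are positively oriented.*
2. *The thin tetrahedron of a valve is positively oriented if and only if*
$$\varepsilon F(v)+N^{-2}\beta_N(v)>0.$$
3. *$Z(0)$ is the complete structure, so $\mathcal T$ is geometric.*

*The functions $\beta_N$ are positive and depend only on the type, sign and length. As $N\to\infty$, they converge uniformly with their first derivatives to a positive function $\beta$ with $\beta(0)=\pi^2/4$.*

*Proof.* We first consider one valve. Develop its private cusp with $p=\infty$. Each $\lambda\in\Lambda$ acts by $z\mapsto e^{H(\lambda)}z+b_\lambda$, where $H(\lambda)=0$ and $b_\lambda=\lambda$ at the regular shape. Direct the cusp so that $H(\mu)=t$. Since $\mu$ and $\gamma$ commute,
$$(e^{t}-1)\,b_\gamma=(e^{H(\gamma)}-1)\,b_\mu.$$
Thus $H(\gamma)=t/\tau$ for a holomorphic function $\tau(t,v)$ with $\tau(0)=\mu/\gamma=(1\pm i)/2$.

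The filling equation $H(\mu)+NH(\gamma)=2\pi i$ becomes
$$t=\frac{2\pi i\,\tau(t,v)}{N+\tau(t,v)}.$$
For large $N$, the contraction principle gives a holomorphic solution $t_N(v)$ on a fixed polydisc, and $Nt_N(v)\to2\pi i\,\tau(0,v)$ uniformly.

**Claim:** *Statement 2 holds for one of the two choices of $\gamma$.*

By (2) and (4), it holds with $\beta_N=-2\varepsilon N^2\operatorname{Im}(t_N^2\Psi)$. These functions converge to
$$\beta(v)=8\pi^2\varepsilon\operatorname{Im}\big(\tau(0,v)^2\,\Psi(0,v)\big).$$
By Cauchy's estimates, their derivatives converge on a smaller polydisc. Since $\tau(0)^2=\pm i/2$, one choice of $\gamma$ gives $\beta(0)=\pi^2/4$. We always make this choice and take $r$ small and $N_*$ large enough for positivity.

**Claim:** *All $T_l$ are positively oriented for small $r$ and large $N_*$.*

Put $\zeta=H(\gamma)=2\pi i/(N+\tau)$. After an affine change of coordinates, the vertex $j\in\mathbb Z$ has label $e^{j\zeta}$. One of the cross ratios of the ordered vertices of $T_l$ is
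$$\frac{\sin^2(l\varphi)}{\sin^2\varphi},\qquad\text{where }\varphi=X+iY=\frac{\pi}{N+\tau}. \tag{5}$$
As $\tau$ is close to $(1\pm i)/2$, both $X$ and $\pi-NX$ are positive and comparable to $1/N$, while $0<|Y|=O(N^{-2})$. Write
$$\sin(l\varphi)=\sin(lX)\cosh(lY)\,(1+i\kappa_l),\qquad \kappa_l=\cot(lX)\tanh(lY).$$
The imaginary part of (5) is a positive multiple of $(1+\kappa_l\kappa_1)(\kappa_l-\kappa_1)$. The first factor is positive because $\kappa_l=O(1)$ and $\kappa_1=O(1/N)$. The second has the sign of $-Y$. This is clear when $lX\ge\pi/2$. Otherwise, it follows from $\tanh(l|Y|)\le l\tanh|Y|$ and $\cot(lX)<\cot(X)/l$.

Hence the cross ratios (5) all lie in the same open half-plane. Equivalently, $T_l$ and $T_{l+1}$ are non-degenerate and lie on opposite sides of their common face $(0,1,l+1)$. It remains to check $T_N$.

In the coordinate $(z-1)/\zeta$, its vertices are within $O(1/N)$ of $0,1,-\tau,1-\tau$. For $\tau=(1\pm i)/2$, the circle through $0,1,1-\tau$ is $|z-\frac12|=\frac12$, and $-\tau$ lies outside it. So $T_N$ lies on the same side of the face $(0,1,N+1)$ as the positively oriented tetrahedron with apex $\infty$ that it replaces. This proves the claim.

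We now assign $u$ to the original cusps and $t_N(v)$ to each private cusp. Lemma 3.5 gives a labelling of the unfilled manifold. Its holonomy kills the filling slopes, so it descends to a labelling of the filled manifold. Let $Z(u)$ be the resulting solution on $\mathcal T$. Statements 1 and 2 follow from the claims, since the remaining tetrahedra are close to quarters of regular octahedra. All choices of constants involved only one block or one valve.

The solution $Z(u)$ determines the multipliers $\exp u_j$ of the meridians, so $Z$ is injective. At $u=0$, all tetrahedra are positively oriented because $F(0)=0$ and $\beta_N>0$. Each meridian is then a non-trivial parabolic, so the whole peripheral holonomy is parabolic. Thus $Z(0)$ is complete. ∎

## 5. Programs

By an *equation* we mean $F(\pm u_j,\pm u_k,\pm u_l)=0$, where $F$ is $F_{\rm I}$ or $F_{\rm II}$. The signs are arbitrary and the variables need not be distinct.

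**Definition 5.1.** A *program* consists of input variables, a variable $u_0$ with the two equations $F_{\rm I}(u_0,\pm u_0,u_0)=0$, and a finite sequence of *steps*. Each step introduces one complex variable and two equations in it and earlier variables. Every equation has to involve $u_0$, and the derivative at the origin with respect to the new variable has to be invertible.

By (3), $u_0=0$ is a non-singular solution of its two equations. We always use this solution and solve the steps in order using the implicit function theorem. There are only finitely many kinds of steps. Thus there is a universal bound such that a step is smooth and non-singular whenever its arguments stay below this bound.

**Definition 5.2.** A smooth map $G:\mathbb C^n\to\mathbb C^{n'}$ is *programmable* if there are programs $\Pi_m$ with $n$ inputs and $n'$ designated output variables such that the following holds as $m\to\infty$. For $\xi$ in any fixed ball, all variables of $\Pi_m$ on input $2^{-m}\xi$ are uniformly $O(2^{-m})$, and $2^m$ times the output converges to $G(\xi)$ in $C^1$.

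Compositions and tuples of programmable maps are programmable. Taking all $\Pi_m$ equal shows that the linear part of the output of any program is programmable.

**Lemma 5.3.** *A map whose components in the coordinates $x,y$ are integer polynomials without constant term is programmable.*

*Proof.* Let $u$ be a new variable and $w$ an earlier one. The equations
$$F_{\rm I}(u,\mp w,u_0)=0,\qquad F_{\rm I}(\mp w,u,u_0)=0,\qquad F_{\rm II}(u,-w,u_0)=0$$
say, to first order,
$$x(u)=\pm y(w),\qquad y(u)=\pm x(w),\qquad x(u)+y(u)=x(w)+y(w).$$
Any two of these three kinds form a step, and they may use different variables $w$, including $u_0$. Repeating the first two kinds, we can place any two existing coordinates, with any signs, into the two coordinates of a new variable. The third kind together with $y(u)=0$ then puts their sum into $x(u)$. Hence all integer linear maps are linear parts of programs. In particular, there is a program $D$ with $D(w)=2w+O(|w|^2)$.

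By (3), the step $F_{\rm I}(u,u_0,w)=F_{\rm I}(u_0,u,u_0)=0$ has the solution $u=S(w)+O(|w|^3)$, where
$$x(S(w))=\tfrac1{16}\big(y(w)^2-x(w)^2\big),\qquad y(S(w))=0.$$
Let $\Pi_m$ be this step followed by $m+3$ copies of $D$. On input $2^{-m}\xi$, let $w_j$ be the value after $j$ copies and put $\omega_j=2^{2m-j}w_j$. Then $\omega_0\to S(\xi)$ in $C^1$. As long as $\omega_j$ stays bounded,
$$\omega_{j+1}=\omega_j+O(2^{j-2m}),\qquad \frac{\partial\omega_{j+1}}{\partial\omega_j}=\mathrm{Id}+O(2^{j-2m}).$$
The errors for $j<m+3$ add up to $O(2^{-m})$. So the $\omega_j$ do stay bounded, all variables are $O(2^{-m})$, and $2^mw_{m+3}=8\omega_{m+3}$ converges to $8S(\xi)$ in $C^1$.

Composing with linear maps, we obtain $s^2/2$ for any integer linear combination $s$ of coordinates. We can then multiply, since $ss'=(s+s')^2/2-s^2/2-s'^2/2$. Sums and products give all the stated polynomials. ∎

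## 6. Realizing a homotopy type

We need to know that small changes to a system of inequalities do not affect its homotopy type.

**Lemma 6.1.** *Let $g_1,\dots,g_l$ be smooth near a compact set $X\subset\mathbb R^n$. Assume that $\{z\in X:\text{all }g_j(z)\ge0\}$ lies in the interior of $X$, and that at each of its points the gradients of the vanishing $g_j$ are linearly independent. If smooth functions $g'_j$ are sufficiently $C^1$-close to the $g_j$ on $X$, then*
$$A=\{z\in X:\text{all }g_j(z)>0\}\quad\text{and}\quad A'=\{z\in X:\text{all }g'_j(z)>0\}$$
*are homotopy equivalent, and $A'$ lies in the interior of $X$.*

*Proof.* A partition of unity gives a vector field $E$, supported in the interior of $X$, with $Eg_j>0$ wherever $g_j=0$ and the other functions are non-negative. By compactness, there is $\delta>0$ such that $A_\delta=\{z\in X:\text{all }g_j(z)\ge-\delta\}$ lies in the interior of $X$ and $Eg_j>\delta$ at the points of $A_\delta$ where $g_j\le\delta$.

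Suppose $|g'_j-g_j|<\delta$ and $|E(g'_j-g_j)|<\delta$. Then $A,A'\subset A_\delta$, and the forward flow of $E$ preserves all three sets. Its time-2 map takes $A_\delta$ into $\{\text{all }g_j\ge\delta\}\subset A\cap A'$. This map therefore gives mutually inverse homotopy equivalences between $A$ and $A'$. ∎

*Proof of Theorem 1.1.* Embed $K$ in some $\mathbb C^n$ as a polyhedron containing $0$. Write a smooth regular neighborhood of $K$ as $\{f\le1\}$, where $f$ is smooth, $f(0)=0$, and $1$ is a regular value. Choose a closed ball $\mathbb B$ containing this neighborhood in its interior. Approximate $f$ in $C^1(\mathbb B)$ by $P/Q$, where $P$ is an integer polynomial in the coordinates $x,y$ with $P(0)=0$, and $Q$ is a positive integer.

By Lemma 5.3, there are programs $\Pi_m$ with one output $u_{\rm out}$ such that $2^mx(u_{\rm out})\to P(\xi)$. Adding steps if necessary, we may assume that every input occurs in an equation.

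**Claim:** *There is a network in which the variables of $\Pi_m$ are distinct cusps, and in which $(u_{\rm out},u_0,u_0)$ and the argument of every equation occur as the triple $v$ of a pants.*

For each of these triples, glue two blocks along one pants. Assign the three variables to the three paths of strands through this pants, directed according to the required signs. Each of the six free pants contains exactly one end of one such path.

For each variable, arrange its paths in a cycle. Glue the pants where one path ends to the pants where the next begins, matching the two ends. This uses every free pants once and turns each variable into one cusp. The network is connected because every triple involves $u_0$. This proves the claim.

The network also has *extra* cusps that carry no variable. Each extra cusp $u$ crosses a pants together with a variable $w$ and an extra cusp $u'$, possibly equal to $u$. Choose one such pants for each $u$ and add the two equations
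$$F_{\rm I}(\pm u,\pm w,\pm u')=0,\qquad F_{\rm I}(\pm w,\pm u,\pm u')=0,$$
with the signs given by a side of this pants.

**Claim:** *For large $m$ and $\xi\in\mathbb B$, the new equations have a non-singular solution of size $O(2^{-m})$ that depends smoothly on $\xi$ and vanishes at $\xi=0$.*

In the coordinates $x,y$, their derivative with respect to the extra cusps is a diagonal matrix with entries $\pm1$, plus an error. Each equation has three arguments, so the error has norm $O(\max_j|u_j|)$ as an operator for the maximum norm. The constant does not depend on the size of the network. The claim follows from the contraction principle.

Let $k$ be the number of cusps. We now have $q=2(k-n)$ equations $F_1=\dots=F_q=0$ and a solution $u(\xi)\in\mathbb C^k$ of size $O(2^{-m})$. Insert a valve of type I and sign $-1$ at the triple $(u_{\rm out},u_0,u_0)$. Let its length $N_0$ be the integer nearest to $\frac\pi2\sqrt{2^m/Q}$. By Theorem 4.2, this valve imposes $G>0$, where
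$$G=2^m\big(-F_{\rm I}+N_0^{-2}\beta_{N_0}\big)(u_{\rm out},u_0,u_0).$$
As $m\to\infty$, the function $G(u(\xi))$ converges to $Q-P(\xi)$ in $C^1(\mathbb B)$.

Take $P/Q$ close enough to $f$ and then fix $m$ large. We then have $N_0\ge N_*$, and $u(\mathbb B)$ lies in the polydisc of Theorem 4.2. Moreover, $G(u(\xi))$ is negative on $\partial\mathbb B$ and has $0$ as a regular value. By Lemma 6.1, the set
$$W=\{\xi\in\mathbb B:G(u(\xi))>0\}$$
is homotopy equivalent to $K$.

Finally, insert two valves for each equation $F_j=0$, with signs $+1$ and $-1$ and a common length $N$. Let $\mathcal T$ and $Z$ be given by Theorem 4.2.

**Claim:** *For large $N$, the triangulation $\mathcal T$ has the required property.*

Regard $\xi$ as $2^m$ times the input coordinates on $\mathbb C^k$. Along $u(\mathbb B)$, the Jacobian of $(\xi,F_1,\dots,F_q)$ is block triangular with invertible diagonal blocks. This map is also injective on the compact set $u(\mathbb B)$, so it gives coordinates on a neighborhood of it. None of this depends on $N$.

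Put $s_j=N^2F_j$, and let $C$ be a common bound for the functions $\beta_N$. For large $N$, the conditions $\xi\in\mathbb B$ and $|s_j|\le C+1$ define a compact subset $X$ of this neighborhood. On $X$, the solution $Z$ is positively oriented exactly when
$$G>0\qquad\text{and}\qquad \pm s_j+\beta^{\pm}_{j,N}>0\quad(1\le j\le q),$$
where $\beta^\pm_{j,N}$ belong to the two valves of $F_j$. In the coordinates $(\xi,s)$, the left sides converge in $C^1$, as $N\to\infty$, to
$$G(u(\xi))\qquad\text{and}\qquad \pm s_j+\beta_j^\pm(u(\xi)).$$

Since $\beta_j^\pm>0$, the two functions with the same index $j$ never vanish together. Thus the limit system satisfies the hypotheses of Lemma 6.1. The set it defines retracts onto $W\times\{0\}$ by scaling $s$.

For large $N$, the set $U=X\cap Z^{-1}(V^+(\mathcal T))$ is therefore homotopy equivalent to $K$ and lies in the interior of $X$. It contains $0$, and $Z(0)$ is the complete structure. By Lemma 2.3, $Z(U)$ is a union of components of $V^+(\mathcal T)$ homeomorphic to $U$. ∎

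*Proof of Corollary 1.2.* A component of a semialgebraic set has the homotopy type of a finite complex. Statements 1 and 2 follow by taking $K$ connected or finite and discrete, respectively.

For statement 3, the algorithms of real algebraic geometry [BPR] decide whether a triangulation is geometric and compute a presentation of $\pi_1V_0^+(\mathcal T)$. Given a finite group presentation, enumerate geometric triangulations together with sequences of Tietze transformations until the given presentation appears. This search terminates by statement 1. An algorithm as in statement 3 would thus decide whether a finitely presented group is trivial, contradicting the Adian–Rabin theorem. ∎

## 7. Discussion

Theorem 1.1 describes the components on which all blocks are nearly regular. We have not shown that our triangulations have no other components. In particular, we do not claim that all of $V^+(\mathcal T)$ is homotopy equivalent to $K$.

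The construction uses many cusps, and some growth is unavoidable. By Theorem 2.2, $V^+(\mathcal T)$ is a closed complex submanifold of a product of half-planes. It is thus a Stein manifold and has the homotopy type of a complex of dimension at most $k$ [AF]. This does not restrict the number of components, and our method does not answer the following.

**Question 7.1.** Is $V^+(\mathcal T)$ connected for every geometric triangulation with one cusp?
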